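\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bx}{\mathbf x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\slope}{\operatorname{sl}}
\newcommand{\Res}{\operatorname{Res}}

\title[Donaldson invariants of any rank]{Donaldson invariants of any rank and Seiberg--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

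\begin{document}

\begin{abstract}
We prove that, for every $N$, the $SU(N)$ Donaldson invariants of a smooth closed $4$-manifold with $b_1=0$ and $b^+>1$ are given by a universal expression of degree $N-1$ in its Seiberg--Witten invariants. So they carry no further information, as Mari\~no and Moore predicted. We assume neither simple type nor a complex structure, and we use no gluing maps.
\end{abstract}
\maketitle

\section{Notations and facts}

Mu\~noz \cite{Mu} described how the Donaldson series changes when two $4$-manifolds are glued along a surface of genus $2$, and he compared the answer with Witten's conjecture \cite{Wi}. Behind that comparison lies the question whether instanton counts detect anything which the Seiberg--Witten invariants miss. The question makes sense in every rank. Mari\~no and Moore \cite{MM} predicted that the $SU(N)$ invariants are an expression of degree $N-1$ in the Seiberg--Witten invariants (see \cite{FuS} for recent physical work), and Kronheimer \cite{Kr} then constructed the invariants. Earlier results are of three kinds.
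\begin{itemize}
\item In rank two, Feehan and Leness \cite{FL} carried out the monopole cobordism programme of Pidstrigach and Tyurin \cite{PT}, subject to a hypothesis on gluing maps.
\item For projective surfaces, Mochizuki \cite{Mo} expressed the algebraic version of the invariants, in any rank, through Seiberg--Witten invariants. See also \cite{GNY,Go2,PU}.
\item For smooth $4$-manifolds and $N>2$, there are computations of examples \cite{Kr,DX} and a structure theorem for $N=3$ \cite{DIS}. Zentner \cite{Ze} set up the higher rank cobordism and gave evidence that it should lead to the predicted relation.
\end{itemize}
Here we establish the relation for smooth $4$-manifolds and all $N$.

Throughout, $X$ is a closed connected oriented smooth $4$-manifold with $b_1=0$, with an orientation of the space $H^+$ of harmonic self-dual forms. Put $\chi_h=(1+b^+)/2$. Cohomology of moduli spaces is \v Cech cohomology with rational coefficients, and line bundles are identified with their Chern classes. For a spin$^c$ structure $\ft$ put $n(\ft)=(c_1(\ft)^2-\sigma)/8$. We call $\ft$ {\em basic} if $SW(\ft)\ne0$. In that case $b^+$ is odd and $n(\ft)\ge\chi_h$. Simple type means that equality always holds.

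Let $E$ be a Hermitian bundle of rank $N\geq2$ with $c_1=c$ and $c_2=k$, and let $\mathbb E$ denote the universal bundle. For $2\le r\le N$ and a cycle $\Sigma$ of dimension $0$ or $2$, put $\mu_r(\Sigma)=(-1)^rc_r(\mathbb E\otimes\det\mathbb E^{-1/N})/\Sigma$. We fix a monomial
$$z=z_1\cdots z_b,\qquad z_a=\mu_{r_a}(\Sigma_a),$$
with the $\Sigma_a$ embedded and in general position. Suppose that $b^+>1$ and that $c$ is {\em coprime} to $N$, that is, its pairing with some integral class is coprime to $N$. Then $D^N_{X,c}(z)$ is the evaluation of $z$ on the moduli space of projectively anti-self-dual connections of dimension $\deg z$, made regular by a holonomy perturbation \cite{Kr,Cu,DX}. For other $c$ it is defined by passing to the blow-up.

We use three standard facts. The first is Uhlenbeck's compactness theorem in the following form (see \cite{Uh} and \cite[\S3.2]{Kr}). Fix $p>4$.

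\begin{thm}\label{uhl}
A sequence of unitary connections on $E$ with $F^+$ bounded in $L^\infty$ has a subsequence which, after bundle isomorphisms, converges weakly in $L^p_{1,loc}$ off a finite set. The limit extends to an $L^p_1$ connection on a bundle with the same $c_1$. The Chern--Weil measures for $c_2$ converge to that of the limit plus an effective $0$-cycle.
\end{thm}

The second concerns orientations \cite{Do,DK,Kr}. The determinant line of $d^*_A+d_A^+$ on $\mathfrak u(E)$ is orientable. A sum $L_1\oplus\dots\oplus L_N$ with instantons added orients it, through the orientation of $H^+$ and the complex structure of the off-diagonal part. For $D^N_{X,c}$ we use $c\oplus0\oplus\dots\oplus0$. In rank two the orientations given by $L_1\oplus L_2$ and $(L_1+L_2)\oplus0$ differ by $(-1)^{L_2^2}$. Applying this to adjacent summands, we see that in any rank the sign between two such orientations is determined by intersection numbers.

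The third is the localization theorem \cite{Hs}, applied to a one-point compactification. Suppose that a torus acts on a locally compact space, and that the stabiliser of each non-fixed point is killed by one of finitely many non-trivial characters. Then restriction to the fixed set is an isomorphism in compactly supported equivariant cohomology once these characters are inverted.

\section{Statement of results}

Fix $X$, $c$ and $z$, and let $k$ be determined by $\deg z$. Choose a spin$^c$ structure $\s$ such that the complex index $n$ of its Dirac operator coupled to $E$ satisfies
\begin{equation}\label{big}
n\ge1\quad\text{and}\quad n>(N-1)\,n(\ft)\ \text{ for all basic }\ft .
\end{equation}
This can always be arranged, by twisting with a large multiple of a class of positive square.

\begin{thm}\label{main}
Let $b^+(X)>1$ and let $c$ be coprime to $N$. Then
$$D^N_{X,c}(z)=\sum_{\ft_1,\dots,\ft_{N-1}}SW(\ft_1)\cdots SW(\ft_{N-1})\,\Phi .$$
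The coefficient $\Phi$ is a universal function of $\chi$, $\sigma$ and the intersection numbers among $c$, $c_1(\s)$, the $c_1(\ft_i)$ and the surfaces $\Sigma_a$. The function depends only on $N$, the $r_a$ and the dimensions of the $\Sigma_a$.
\end{thm}

A residue formula for $\Phi$ is given in \eqref{formula}. We do not reduce it to the closed trigonometric expression proposed in \cite{MM,Go2}. For $N=2$ the theorem is a version of the formula of \cite{FL}, so its interest lies in the ranks $N\ge3$.

\begin{cor}\label{nonew}
Let $X$ and $X'$ have $b_1=0$ and $b^+>1$.
\begin{enumerate}
\item An isometry of intersection lattices which preserves the Seiberg--Witten invariants preserves $D^N_{X,c}(z)$, for all $N$, $c$ and $z$.
\item If the Seiberg--Witten invariants of $X$ vanish, so do its Donaldson invariants of every rank. In particular they vanish when $b^+$ is even.
\end{enumerate}
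\end{cor}

In (1), $SW$ is regarded as a function on the lattice, by summing over spin$^c$ structures with the same real Chern class. For example, knot surgeries \cite{FS2} on a K3 surface along knots with the same Alexander polynomial have the same invariants in every rank. The last assertion of (2) is not forced by parity, since for odd $N$ the moduli spaces are even dimensional for every $X$.

The coefficients are built from the contribution $Z_\ell(z)\in\Q(t_1,\dots,t_N)$ of a connection on $L_1\oplus\dots\oplus L_N$ with $\ell$ point instantons. This is defined in section \ref{abelian} for any closed spin$^c$ $4$-manifold $M$. With formal variables satisfying $u_1^2=\dots=u_b^2=0$, put
$$Z(M)=\sum_{\ell\ge0}u_0^\ell\,Z_\ell\Big(\prod_a(1+u_az_a)\Big).$$

\begin{thm}\label{local}
There are universal series $U_\nu$ such that
$$Z(M)=Z_0(1)\exp\Big(\sum_\nu\nu(M)\,U_\nu\Big).$$
Here $\nu$ runs over $\chi$, $\sigma$, the degrees of the $0$-cycles $\Sigma_a$, and the intersection numbers among $c_1(\s)$, the $L_i$ and the surfaces $\Sigma_a$. Moreover
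$$Z_0(1)=\prod_it_i^{-n(\s\otimes L_i)}\prod_{i<i'}(t_i-t_{i'})^{(L_i-L_{i'})^2+(\chi+\sigma)/2}.$$
\end{thm}

The same argument proves the conjecture of Kotschick and Morgan \cite{KoM}, on which G\"ottsche's wall-crossing formula \cite{Go1} rests. The conjecture is deduced in \cite{FL} from a gluing hypothesis, and a proof by bubble trees is given in the preprint \cite{Ch}.

\begin{cor}\label{wall}
Let $X$ be simply connected with $b^+=1$, and let $N=2$ and $c\not\equiv0\pmod2$. The wall-crossing term of a class $\zeta$ is, up to the usual orientation sign, a polynomial in $\zeta$ and the intersection form. Its coefficients depend only on $\zeta^2$, $p_1$ and $\sigma$.
\end{cor}

We prove theorem \ref{main} by splitting off one line bundle at a time. The bundles already split off stay inside the rank $N$ problem, so the link of a lower stratum never has to be described. Theorem \ref{local} comes from cutting and regluing $M$ in $\ell+1$ places, one of which must be free of bubbles.

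The recursion on the rank and the shape of the answer follow Mochizuki \cite{Mo}. Removing the trace of the quadratic term, in section \ref{first}, is an idea of Zentner \cite{Ze}. Theorem \ref{local} is a smooth counterpart of \cite{EGL}. We also borrow the rotation used in proofs of excision for the index, the truncation of \cite{GM} and the residue formula of \cite{Ka}.

\section{Integration over spaces of ideal solutions}\label{integration}

Let $M$ be a closed Riemannian spin$^c$ $4$-manifold, possibly disconnected, with Hermitian line bundles and connections $(L_i,B_i)$, $1\le i\le m$. A {\em configuration} $x=(A,\Psi,s_1,\dots,s_m,v,\bx)$ consists of
\begin{itemize}
\item an effective $0$-cycle $\bx$ and an $L^p_1$ unitary connection $A$ on a rank $N$ bundle $E$ with $c_1=c$ and $c_2=k-\deg\bx$;
\item fields $\Psi\in L^p_1(S^+\otimes E)$ and $s_i\in L^p_2(\operatorname{Hom}(L_i,E))$;
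\item a point $v$ of a finite dimensional space $V$ (the {\em variables}).
\end{itemize}
The gauge group consists of all unitary automorphisms. The torus $T=U(1)^m$ rotates the $s_i$ and acts linearly on $V$. Let $t_i$ be the Chern class of the character $\mathcal L_i$ for which $s_i$ defines a map $L_i\otimes\mathcal L_i\to\mathbb E$. The weights of $V$ will be of the form $0$, $t_i$ or $t_i-t_{i'}$. The metric and the $B_i$ may depend smoothly on variables of weight zero. The cycles may be slices of generic submanifolds of $M\times\R$.

Put $f_A=\frac{\sqrt{-1}}{2\pi}F_A^+$, let $\Delta_A$ be the covariant Laplacian, and put
$$\mathcal F(x)=\big(f_A,\ D_A\Psi,\ (1+\Delta_A)s_i,\ 0\big).$$
The last entry lies in a second finite dimensional representation. Let $\cB_\Lambda$ be the set of gauge classes for which $\|\mathcal F\|_\infty$, $\|\Psi\|_2$ and $|v|$ are at most $\Lambda$, with convergence as in theorem \ref{uhl}. On $\cB_\Lambda$ the $s_i$ are bounded in $L^\infty$ by Kato's inequality. So is $\Psi$, by the Weitzenb\"ock formula and Moser iteration. Bounded fields have removable point singularities, so $\cB_\Lambda$ is compact. It is metrizable as in \cite[\S4.4]{DK}.

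A gauge equivariant map from an open subset of $\cB_\Lambda$ to sections is {\em tame} if it is bounded in $L^\infty$ and takes convergent sequences to $L^2$ convergent ones. A {\em problem} is an equation
$$\mathcal F(x)=\kappa(x)$$
on an invariant open subset of $\{\|\Psi\|_2<\Lambda,\ |v|<\Lambda\}$, with $\kappa$ tame, $T$-equivariant and $\sup|\kappa|<\Lambda$. Its solution set $\cZ$ is locally compact. We enlarge $\Lambda$ when necessary. If the solutions obey an a priori bound, terms such as $s_i$ or $\Psi\Psi^*$ in $\kappa$ are understood to be truncated above that bound.

A {\em stratum} is obtained by fixing the multiplicities of $\bx$ and which of its points lie on which $\Sigma_a$. A tame map is {\em smooth} if, on each stratum, it extends to a bounded smooth map on an open set of the Banach manifold of configurations, with compact derivative into $L^p$. A smooth problem is {\em regular} if it is transverse on each stratum.

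If $\psi$ is $\Psi$ or some $s_i$, let $E(\psi)$ be the smallest parallel subbundle in which $\psi$ takes values. Parallel projections converge along subsequences, so $\rk E(\psi)$ is lower semicontinuous. We call $x$ {\em cyclic} if the $E(\psi)$ together span $E$. This is an open condition, and the gauge group acts freely on cyclic configurations.

\begin{lem}\label{words}
For each $\psi$ there are smooth tame sections $w_1,w_2,\dots$ of $E$ whose span is dense in $L^p(E(\psi))$ at every configuration. On a compact set of cyclic configurations, $\kappa$ can be approximated uniformly in $L^2$ by smooth equivariant tame maps bounded strictly by $\Lambda$. Where $T$ acts freely, the approximating problem can be taken regular.
\end{lem}

\begin{proof}
Contract $\psi$ with a countable dense set of smooth sections of $(S^+)^*$ or $L_i$. Then apply repeatedly the operator $(1+\Delta_A)^{-1}$ and multiplication by a countable dense set of smooth functions. The resulting sections depend smoothly on the configuration, with compact derivative into $C^0$. They are bounded, since $(1+\Delta_A)^{-1}$ does not increase the $L^\infty$ norm.

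Along a convergent sequence, the sections $(1+\Delta_A)^{-1}w$ are bounded and have bounded energy. Any limit solves the limiting equation off a finite set. It therefore solves it everywhere, because points have capacity zero. So the sections are tame. The same argument shows that the eigenvalues and spectral projections of $\Delta_A$ vary continuously on $\cB_\Lambda$.

The orthogonal projection onto the closed span commutes with functions and with $\Delta_A$. Since $[\Delta_A,g]=\Delta g-2\nabla_{\operatorname{grad}g}$, it is a parallel bundle map, hence the projection onto $E(\psi)$. So the sections span almost every fibre of $E(\psi)$, and their span is dense in $L^p$.

The same commutator shows that a cyclic $(A,\Psi,s)$ is determined up to gauge by the inner products of all these sections. Together with $v$ and the integrals of smooth functions against $c_2(A)+\bx$, these inner products separate points. They therefore provide smooth partitions of unity.

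Near a given point, approximate $\kappa$ by a combination of the $w_n$ and $w_nw_{n'}^*$ with fixed smooth coefficients, followed by a fibrewise cut-off. Then patch, and average over $T$. Where $T$ acts freely, the same construction gives countably many smooth equivariant maps whose values span a dense subspace at each point. The Sard--Smale theorem, applied on each stratum to their rapidly convergent combinations, gives regularity.
\end{proof}

\begin{prop}\label{int}
If all solutions are cyclic and $T$ acts freely, there is a linear map $\la\,\cdot\,\ra:H^*_c(\cZ/T)\to\Q$, integration against $z$, with the following properties.
\begin{itemize}
\item[(a)] It is compatible with extension by zero from open subsets. It is unchanged by adding a variable $v$ with the equation $v=0$. It is unchanged by adding a field $s$, its circle, and a variable $\lambda\in\C$, with the equations $\Delta_As=\lambda s$ and $\|s\|_2=1$, near a simple eigenvalue.
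\item[(b)] Add an equation $g=0$, where $g$ is a continuous equivariant map to an oriented representation. Then the new functional takes $\beta$ to $\la\beta\cdot g^*\mathrm{Thom}\ra$.
\end{itemize}
\end{prop}

\begin{proof}
First let the problem be regular, and let $\cM=\cZ/T$ have top stratum of dimension $d$. The class $z_a$ is defined on the open set $\iota_a:U_a\subset\cM$ where $\bx$ misses $\Sigma_a$. It lifts uniquely to a class on $\cM$ with coefficients in the complex of sheaves
$$\cK_a=\tau_{\le\deg z_a}R\iota_{a*}\Q .$$
So $z$ has coefficients in $\cK=\bigotimes\cK_a$.

A point of $\bx$ lowers the index by at least $4N-2$. It may lie on no cycle, on one surface, on two surfaces, or on a $0$-cycle. Its position then has $4$, $2$, $0$ or $0$ parameters, and it contributes at most $0$, $2N-2$, $4N-4$ or $2N$ to the top degree of the stalks of $\cK$. Hence $H^i_c(S;\cK)=0$ for $i>d-2$ on every lower stratum $S$. The exact sequences of the stratification give
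\begin{equation}\label{top}
H_c^d(\cM;\cK)=H_c^d(\cM^{top}),\qquad H^i_c(\cM;\cK)=0\quad(i>d).
\end{equation}
Nothing is needed about how the strata fit together. We define $\la\beta\ra$ by integrating $\beta z$ over the oriented manifold $\cM^{top}$. By \eqref{top}, properties (a) and (b) for regular problems reduce to the usual statements on the top stratum.

In general, $\beta$ comes from a relatively compact open set. By continuity of \v Cech cohomology it extends, with compact support, to a closed neighbourhood of $\cZ/T$ in that set. By compactness this neighbourhood contains the solutions of any close enough approximation. We integrate over a regular one. Two such approximations are joined by a regular problem with an extra real variable, so the regular case of (b) shows that they give the same number. Approximating $\kappa$ and $g$ together gives (a) and (b) in general.
\end{proof}

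Suppose that a problem depends on a real variable $\theta$, and that the support of $\beta$ is proper over the $\theta$-axis. Then (b) shows that $\la\beta\ra$ is independent of $\theta$. We call this {\em homotopy invariance}.

The first two paragraphs of the proof also apply to Kronheimer's regular moduli spaces, where they give $\la1\ra=D^N_{X,c}(z)$. Indeed, a geometric representative of $z_a$ gives a lift supported on the union of that representative and the set where $\bx$ meets the chosen neighbourhood of $\Sigma_a$. These supports meet exactly in the finite set counted by the invariant.

If the solutions are cyclic but $T$ does not act freely, add a variable in a product $S$ of large spheres on which it does. There is a unique map $\int:H^*_{c,T}(\cZ)\to\Q[t]$ such that $\la\gamma\varphi\ra$ is the integral of $\varphi\int\gamma$ over $S/T$, for all polynomials $\varphi$ and all large $S$; consistency in $S$ follows from (b). For a product of two problems, with $T$ acting freely on the second, we have
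\begin{equation}\label{prod}
\la\gamma\times\beta\ra=\Big\la\Big(\int\gamma\Big)\beta\Big\ra .
\end{equation}
To see this, make the first problem times $S$ regular, and pull the perturbation back by a generic equivariant map from the second factor to $S$. The solution space becomes a fibre product over $S/T$. Then \eqref{prod} is the K\"unneth formula for the diagonal of $S/T$. In particular $\int$ is multiplicative.

\subsection*{Iterated boundaries}

The stabiliser in $T$ of a cyclic configuration is defined by setting some coordinates equal to each other or to $1$, so it is connected. Let $T_j$ be the product of the first $j$ circles. Let $\cZ_j\subset\cZ/T$ consist of the cyclic solutions with stabiliser $T_j$. Then $\cZ_{j-1}\cup\cZ_j$ is locally closed, and there is a connecting map $\delta_j:H_c^*(\cZ_j)\to H_c^{*+1}(\cZ_{j-1})$.

Determinant connections do not bubble. So $y=c_1(\det\mathbb E)/N$, taken at a base point, is defined on the whole cyclic locus. For $\beta\in H^*_c(\cZ_j)$ and $\varphi\in\Q[y,t]$ put
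$$I_j(\beta,\varphi)=\la\varphi\cdot\delta_1\cdots\delta_j\beta\ra .$$

Let $\cR_j$ be obtained from $\Q[y,t_1,\dots,t_m]$ by inverting $t_i$ and $t_i-t_{i'}$, for $i\le j$ and $i<i'$. We extend $I_j$ to $\varphi\in\cR_j$. A product $e$ of these characters is the Euler class of a representation $V_e$. Define $I_j(\beta,\varphi/e)$ to be $I_j(\beta,\varphi)$ for the problem with $V_e$ added as free variables. This does not change $\cZ_j$. The connecting maps commute with restriction to the zero of $V_e$, so (b) gives $I_j(\beta,\varphi e/e)=I_j(\beta,\varphi)$. Hence the extension is well defined and linear.

Connecting maps also commute, up to sign, with Thom classes. So $I_j$ inherits (a), (b) and homotopy invariance, provided in (b) that the stabilisers act trivially on the target of $g$. In particular, a change of $\kappa$ which vanishes on the $T_j$-fixed configurations does not affect $I_j$.

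\section{The abelian case}\label{abelian}

Take $m=N$ and $k=c_2(\bigoplus L_i)+\ell$. Let $o$ be the configuration with $A=\bigoplus B_i$, $\Psi=0$, $v=0$ and $s_i$ the inclusions. Put $F=\{o\}\times\operatorname{Sym}^\ell M$ and
$$\pi_i=s_is_i^*/\max(|s_i|^2,\tfrac12).$$
The $T$-fixed configurations near $F$ are sums of line bundles with $\Psi=0$.

We call a problem near $F$ {\em local} if its variables and finite dimensional equations have weight zero, $o$ is a solution, and on the fixed configurations the equations are smooth and independent of $\bx$. An example is
\begin{equation}\label{ref}
f_A=\sum f_{B_i}\pi_i,\qquad D_A\Psi=0,\qquad\Delta_As_i=0 .
\end{equation}
It is {\em non-degenerate} if the linearisation at $o$ of the equations on fixed configurations is invertible. Convergence of fixed solutions is strong, by ellipticity. So in this case $F$ is isolated among the fixed solutions, and we shrink the domain so that there are no others. We define
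$$Z_\ell(z)=\int\gamma,\qquad\text{where }\gamma\in H^*_{c,T}(\cZ)\otimes\Q(t)\text{ restricts to }1\text{ on }F.$$
Only the characters $t_i$ and $t_i-t_{i'}$ need to be inverted.

The orientation is fixed as follows. A configuration near $F$ is $C^0$ close to $o$ outside some small balls. By excision, its determinant line is the product of the line at $o$ and the canonically oriented lines of framed bundles on $S^4$. At $o$, the part of weight zero is invertible, and the rest is complex with weights $t_i$ and $t_i-t_{i'}$, $i<i'$. This rule is continuous in families.

\begin{lem}\label{indep}
Non-degenerate local problems exist. The function $Z_\ell(z)$ is independent of the problem, the metric, the $B_i$ and the choice of the $\Sigma_a$ in their homology classes. Also $Z(M_1\sqcup M_2)=Z(M_1)Z(M_2)$, and $Z_0(1)$ is as stated in theorem \ref{local}.
\end{lem}

\begin{proof}
Any family of local problems over a cube can be made non-degenerate in two steps. First add finitely many variables to make the linearisations surjective. They enter the equations through constants, forms times $\pi_i$, and functions times $s_i$, with cut-offs in the cube. Then add finitely many equations which, on fixed configurations, are linear functionals trivialising the bundle of kernels. Extend them invariantly by Tietze's theorem.

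At a vertex which is already non-degenerate we take the cut-offs to vanish. The new equations are then homotopic to an invertible linear system in the new variables, so by (a) they do not change $Z_\ell$. Any two choices are joined by a path of local problems, after adding trivial variables. Homotopy invariance gives the independence.

Multiplicativity follows from \eqref{prod}. For $\ell=0$ there is no bubbling, and $Z_0(1)$ is the inverse Euler class of the index of the linearisation at the isolated fixed point $o$. The index theorem gives the stated value.
\end{proof}

\begin{prop}\label{cut}
Suppose that $M$ contains two disjoint copies of a cylinder $I\times Y$, with $Y$ closed, carrying the same metric and spin$^c$ data. Suppose that they miss the cycles and that the $(L_i,B_i)$ are trivial on them. Let $M'$ be obtained by cutting both cylinders and regluing them crosswise. Then $Z(M')=Z(M)$.
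\end{prop}

\begin{proof}
The two series have the same invertible constant term. So it is enough to show that their squares agree, that is, that $Z_\ell(M\sqcup M)=Z_\ell(M'\sqcup M')$ for every $\ell$ and every monomial. In $M\sqcup M$ the cylinder has four sheets, and the regluing is by an even permutation $O_1\in SO(4)$.

Choose disjoint closed intervals $I_0,\dots,I_\ell$ in $I$, and call the four sheets over $I_q$ the $q$-th collar. For $J\subset\{0,\dots,\ell\}$, let $M_J$ be obtained from $M\sqcup M$ by regluing at the right end of $I_q$ for each $q\in J$. Then $M_J$ is $M\sqcup M$ if $|J|$ is even, and $M'\sqcup M'$ if $|J|$ is odd.

{\em Comparison away from bubbles.} Let $q\notin J$. Consider configurations on $M_J$ near those points of $F$ whose cycle misses the $q$-th collar. On a neighbourhood of the collar the matrix $s=(s_1,\dots,s_N)$ is nearly unitary. So there is a unique gauge in which it is positive Hermitian. In this gauge write $A=d+a$ and $\xi=(a,s-1,\Psi)$. Then $\xi$ is small in $C^0$, and $s-1$ is small in $C^1$.

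Choose a path $O(\tau)\in SO(4)$, $\tau\in I_q$, equal to $1$ near the left end and to $O_1$ near the right end. Replace $\xi$ by $O(\tau)\xi$ in the collar, with $O(\tau)$ acting on the sheets. This gives a configuration on $M_{J\cup\{q\}}$. The operation is $T$-equivariant, invertible and smooth on strata. It preserves convergence, and it changes the bounds by at most a constant factor.

The highest order part of $\Delta_As$ is $\Delta s+(d^*a)s$. The map $(P,P')\mapsto P+P's$, with $P$ Hermitian and $P'$ skew-Hermitian, is a pointwise isomorphism. After inverting it, the highest order part of \eqref{ref} in the collar is $(d^+a,d^*a,\Delta s,D\Psi)$. This is linear and the same on all sheets, so it commutes with $O(\tau)$ up to lower order terms. Therefore, after a pointwise linear identification of the targets, \eqref{ref} on $M_{J\cup\{q\}}$ becomes \eqref{ref} on $M_J$ plus a smooth tame term. This term is supported in the $q$-th collar and vanishes at $o$.

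{\em The family.} Introduce $\theta\in\R^{\ell+1}$. Over the region where $\theta_q<1$ for $q\notin J$ and $\theta_q>0$ for $q\in J$, use configurations on $M_J$. Allow $\bx$ to meet the $q$-th collar only when $\theta_q\notin[0,1]$. Glue these charts by the operations above, which commute since the collars are disjoint. In the $q$-th collar, interpolate linearly between the two versions of \eqref{ref} as $\theta_q$ goes from $1/3$ to $2/3$.

The constructions of section \ref{integration} are made with charts and partitions of unity, so they apply to this family. Make it non-degenerate as in lemma \ref{indep}. Its fixed solution set is
$$\Omega=\{(\theta,\bx):\ \bx\text{ misses the $q$-th collar whenever }\theta_q\in[0,1]\}.$$
Localization and $\int$ give a linear map $H^*_c(\Omega)\to\Q(t)$. Let $e_a$ be the Thom class of the point $a\in\R$. By (b), this map takes the compactly supported class
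$$\beta=\prod_q\theta_q^*(e_2-e_{-1})$$
to $\pm\sum_J(-1)^{|J|}Z_\ell(M_J)=\pm2^\ell\big(Z_\ell(M\sqcup M)-Z_\ell(M'\sqcup M')\big)$.

{\em Vanishing of $\beta$.} Choose disjoint neighbourhoods of the $I_q$. For each $q$ take a continuous function $I\to[0,1]$ which vanishes exactly on $I_q$ and equals $1$ outside its neighbourhood. Extend it by $1$ off the cylinder, and let $d_q(\bx)$ be its minimum on $\bx$. Put
$$H=(\R\times[0,1])\setminus([0,1]\times\{0\}).$$
The pairs $(\theta_q,d_q)$ define a proper map $\Omega\to H^{\ell+1}$, and $\beta$ is pulled back by it. The class $e_2-e_{-1}\in H^1_c(H)$ restricts to zero on $\R\times\{1\}$, so it comes from the open set $\{d<1\}$. Hence $\beta$ comes from the subset of $\Omega$ where all $d_q<1$. That subset is empty, because $\bx$ has at most $\ell$ points.
\end{proof}

\begin{proof}[Proof of theorem \ref{local}]
The series $\mathcal U(M)=\log(Z(M)/Z_0(1))$ is additive under disjoint union. Consider a spin$^c$ bordism over which the $L_i$ and the $\Sigma_a$ extend. Choose a Morse function whose critical points miss the extended cycles. By lemma \ref{indep}, $\mathcal U$ is constant between critical levels. Near a critical point all the data are trivial.

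At a critical point of index $0$ we add $\mathcal U(S^4)$. For index $1$, proposition \ref{cut} with $Y=S^3$ gives $\mathcal U(M)=\mathcal U(M')+\mathcal U(S^4)$, where $M'$ is the result of the surgery. In particular $\mathcal U(S^1\times S^3)=0$. For index $2$, the proposition with $Y=S^1\times S^2$ gives
$$\mathcal U(M)+\mathcal U(S^2\times S^2)=\mathcal U(M')+\mathcal U(S^4).$$
Taking $M=S^1\times S^3$ shows that $\mathcal U(S^2\times S^2)=2\,\mathcal U(S^4)$. The other indices give the inverse moves.

So $\mathcal U-\frac12\chi\,\mathcal U(S^4)$ is an additive bordism invariant with values in a rational vector space. Rational spin$^c$ bordism of $(\C P^\infty)^h$ in dimension four is detected by $\sigma$ and the products of the degree two classes. The $0$-cycles contribute only their degrees. The theorem follows.
\end{proof}

Write $\Res$ for the coefficient of $(t_1\cdots t_N)^{-1}$ in the expansion for $|t_1|\gg\dots\gg|t_N|$.

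\begin{lem}\label{residue}
For a non-degenerate local problem and $\varphi\in\cR_N$ we have $I_N(1,\varphi)=\pm\Res(\varphi Z_\ell(z))$, where $y=\frac1N\sum t_i$ and the sign is universal.
\end{lem}

\begin{proof}
Use the connecting maps in equivariant cohomology. On $F$ we have $y=\frac1N\sum t_i$. Choose $\gamma\in H^*_{c,T}(\cZ)$ which restricts on $F$ to a product $e$ of characters. Write $\varphi/e=\varphi'/e(V)$, where $\varphi'$ is a polynomial and $V$ contains every weight $t_i$. Let $V_j\subset V$ be the set with stabiliser $T_j$.

For $\beta\in H^*_{c,T}(V_j)$, the class $\gamma\times\beta$ on $\cZ^{T_j}\times V_j$ extends over $\cZ^{T_{j-1}}\times V_j$. By naturality $\delta_j(\gamma\times\beta)=\pm\gamma\times\delta_j\beta$. By induction and \eqref{prod}, $I_N(1,\varphi)$ is the integral of $\pm\varphi'\cdot(\int\gamma)\cdot\delta_1\cdots\delta_N1$ over $V_0/T$.

Split $V$ into summands, the $i$-th having the weights $t_i$ and $t_i-t_{i'}$ with $i'>i$. Then $\delta_1\cdots\delta_N1$ is dual to the product of their unit spheres. The quotient of this product by $T$ is a tower of projective bundles. Integration over the tower, first in $t_1$, then in $t_2$ and so on, is $\Res(\,\cdot\,/e(V))$.
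\end{proof}

\begin{proof}[Proof of corollary \ref{wall}]
Everything above holds with $\Psi$ omitted, if we give $s_N$ weight zero. Take a generic path of metrics $g_\tau$ and the equation $f_A=\eta$, with variables $\tau$ and $\eta\in H^+$. There are no projectively flat connections, and the irreducible solutions are regular \cite[\S4.3]{DK}. The parametrised Uhlenbeck space is compact. So the change of the invariant is the sum of $\pm\la\delta1_F\ra$ over the reducible loci $F$. These come from splittings $L_1\oplus L_2$ for which $\zeta=L_1-L_2$ defines a wall.

Near $F$ add $s_1$ and $s_2$ as lowest eigenvectors. The result is a local problem, which is non-degenerate because the wall is crossed transversally. By lemma \ref{residue} its contribution is $\pm\Res_{t_1}Z_\ell(z)$. Tensoring with $L_2^{-1}$ replaces $(L_1,L_2)$ by $(\zeta,0)$, and theorem \ref{local} gives the result.
\end{proof}

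\section{Pairs and their reducible solutions}\label{pairs}

From now on $M=X$ has volume $1$ and $b^+>1$, and $\pm$ denotes a sign depending only on $N$, $j$ and $b^+$. Choose orthonormal $\omega,\omega'\in H^+$, and put
$$\varpi=|\omega|^2\omega'-\la\omega,\omega'\ra\omega .$$
Pointwise, $\la\varpi,\omega\ra=0$ and $\la\varpi,\omega'\ra\ge0$. The last function is positive on a dense open set. Otherwise $\omega'=g\omega$ on an open set where $\omega\neq0$. Then $dg\wedge\omega=0$ makes $g$ locally constant, which contradicts unique continuation.

Put $\nu(\Psi)=\tr_{S^+}(\Psi\Psi^*)/(1+|\Psi|^2)$. Let $q(\Psi)$ be the quadratic map, with values in Hermitian self-dual forms, for which the Weitzenb\"ock formula reads
$$\|D_A\Psi\|^2=\|\nabla_A\Psi\|^2+(f_A,q(\Psi))+O(\|\Psi\|^2).$$
Let $a,a'$ be the eigenvalues of $\Psi^*\Psi$ at a point. Up to a common constant, $|q|^2=a^2+a'^2+4aa'$ and $|\tr q|^2=(a-a')^2$. So $|\tr q|\le|q|$, and $|q|$ is comparable to $|\Psi|^2$.

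Fix $0\le j<N$ and $(L_i,B_i)$ for $i\le j$, and put $r=N-j$. With variables $\eta,\eta_i\in H^+$ and small $\lambda_i\in\C$, consider the equations
\begin{equation}\tag{$E_j$}
\begin{gathered}
\Delta_As_i=\lambda_is_i,\quad\|s_i\|_2=1,\qquad D_A\Psi=0,\quad\|\Psi\|_2=1,\\
f_A=\sum_{i\le j}(f_{B_i}+\eta_i)\pi_i+\eta\Big(1-\sum_{i\le j}\pi_i\Big)+G .
\end{gathered}
\end{equation}

Let $\cY$ be the locally closed set of {\em split} configurations. These are the $T_j$-fixed ones for which $E=E(s_1)\oplus\dots\oplus E(s_j)\oplus E'$, each $E(s_i)$ is a line bundle with $|s_i|^2>\frac12$, and the other fields lie in $E'$. On $\cY$ the perturbation $G$ will always be supported in $E'$. Since $b_1=0$, a split solution has $\eta_i=0$ and the connection $B_i$ on $E(s_i)$. So it amounts to an ideal solution of
$$f_A=\eta+G,\qquad D_A\Psi=0,\qquad\|\Psi\|_2=1$$
on the rank $r$ bundle $E'$. Unless otherwise stated, solutions are split and are taken modulo $T$. The set $\cZ_j\cap\cY$ is open in $\cZ_j$. On it $I_j$ depends only on the restriction of the equations to $\cY$.

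For a parallel subbundle put $\slope=c_1/\rk$. The curvature is bounded in $L^2$ on $\cB_\Lambda$, so only finitely many slopes occur. Call a positive number a {\em gap} if it is smaller than every non-zero $|(\slope E_1-\slope E_2)\cdot\omega|$ and $|(\slope E_1-\slope E_2)\cdot\omega'|$.

Take $G=\epsilon\,\varpi\otimes\nu(\Psi)$ with $\epsilon>0$ small. Suppose that a solution has $E'=E(\Psi)\oplus E_0$ with $E_0\ne0$. Taking traces on the two summands gives
\begin{equation}\label{test}
\rk E(\Psi)\,(\slope E(\Psi)-\slope E_0)\cdot\omega'=\int\la\omega',\tr G\ra .
\end{equation}
The right side is positive and smaller than a gap, which is impossible. So the solutions form a compact subset of $\cZ_j$. We define the {\em pair invariant}
$$J_j(\varphi)=I_j(1,\varphi),\qquad\varphi\in\cR_j .$$
It is independent of the small $\epsilon$. For $r\ge2$ we will express it through the $J_{j+1}$.

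\begin{lem}\label{apriori}
Let $r\ge2$, $\tau\geq0$ and $i=\rk E(\Psi)$. Consider
$$G=\tau q(\Psi)-\frac{\theta\tau}{i}(\tr q,\omega')\,\omega'\otimes\pi_{E(\Psi)}+G_0 ,$$
where $|G_0|\le1$, $\theta\in[0,1]$, and $\theta=0$ if $i=1$. There is $\tau_0$ such that there are no solutions with $\tau\ge\tau_0$. For $\tau\le\tau_0$, the quantities $\eta$, $\Psi$ and $f_A$ are uniformly bounded in $L^\infty$.
\end{lem}

\begin{proof}
Let $h$ be the harmonic part of $\tr q$, and put $h'=(h,\omega')$. Both are bounded, as $\|\Psi\|_2=1$. The trace of the equation gives $r\eta=-\tau h+\theta\tau h'\omega'+O(1)$. Hence
$$(f_A,q)=\tau\Big(\|q\|^2-\frac{\theta h'^2}{i}-\frac{\|h\|^2-\theta h'^2}{r}\Big)+O(1)\ge\frac\tau2\|q\|^2-C.$$
Since $\|q\|$ is bounded below, the Weitzenb\"ock formula bounds $\tau$, and then $\eta$. The term $\tau q$ has the favourable sign pointwise, whether truncated or not. So $\Delta|\Psi|^2\le C|\Psi|^2$, which bounds $\Psi$.
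\end{proof}

\subsection*{Separating the reducibles}

The bundle $E_0$ may itself be reducible, so reducible solutions of different types can accumulate on one another. We prevent this with a perturbation.

Let $\psi$ be $\Psi$, or a further field $s=s_{j+1}$. When $s$ is present, we consider only configurations which satisfy its eigenvalue equation. Let $S_i\subset\cY$ be the set where $\rk E(\psi)=i$, and write $E'=E(\psi)\oplus E_0$. With the sections of lemma \ref{words} put
$$P=\sum2^{-n}\frac{w_nw_n^*}{1+|w_n|^2}.$$
It is tame, and its image is $E(\psi)$ almost everywhere. Let $p_1\ge p_2\ge\cdots$ be its pointwise eigenvalues.

Put $d^2=\int\sum_{a>i}p_a$. Then $P/(P+d)$, read as $\pi_{E(\psi)}$ where $d=0$, is tame on $\{\rk E(\psi)\ge i\}$. Indeed, as we approach rank $i$, its first $i$ eigenvalues tend to $1$ in measure, and the others have integral at most $d$. We use this, and Tietze's theorem for scalar coefficients, to extend equations off $S_i$.

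Let $\kappa_1$ be the right side of the curvature equation. Let $\Pi$ be the projection onto the $r-i$ lowest eigenspaces of $P$ in $E'$, chosen measurably. For $x\in S_{i'}$ with $i<i'<r$, and a parallel subbundle $0\ne E''\subset E_0$, put
$$\Theta(x,E'')=\int\Big\la\omega,\ \tr\Big[(\kappa_1-f_A)\Big(\frac{\Pi}{r-i}-\frac{\pi_{E''}}{\rk E''}\Big)\Big]\Big\ra .$$
We call the equations {\em good} along $C\subset S_i$ if $\Theta>0$ for all such $(x,E'')$ with $x$ near $C$. Then no such $x$ is a solution. Goodness is a convex condition on $\kappa_1$. Also $\Theta$ is unchanged by adding $\varpi$ times any endomorphism, and it does not decrease on adding $\omega\otimes Q$ with $Q\ge0$ and $Q|_{E''}=0$.

\begin{lem}\label{good}
Suppose that at each point of $C\subset S_i$ all parallel subbundles of $E_0$ have the same value of $\slope\cdot\,\omega$. Suppose also that $\kappa_1$ is scalar on $E_0$ along $S_i$ near $C$. Then there is an arbitrarily small tame $Q\ge0$ such that $\kappa_1+\omega\otimes Q$ is good along $C$. It vanishes where $\rk E(\psi)\le i$. At each configuration it is either zero or has image $E(\psi)$ almost everywhere.
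\end{lem}

\begin{proof}
The condition on slopes holds on a neighbourhood of $C$ in $S_i$, because parallel subbundles converge along subsequences and there are finitely many slopes. Let $x$ tend to a point of this neighbourhood. Then $\Pi\to\pi_{E_0}$ in $L^2$, and along a subsequence $E''$ tends to a parallel subbundle of $E_0$. Also $\kappa_1$ converges in $L^2$ and $f_A$ converges weakly. The two hypotheses give $\Theta\to0$.

On a metric space, a bounded function which tends to zero along a closed set is dominated by a continuous function vanishing there. So there is an arbitrarily small invariant continuous function $\rho\ge0$, zero where $\rk E(\psi)\le i$, with $\rho>2r|\Theta|$ for all $(x,E'')$ near $C$.

Where $\rk E(\psi)>i$, define $\lambda>0$ by
$$\int|\omega|^2\sum_{a>i}\frac{p_a}{p_a+\lambda}=\frac12 .$$
The left side decreases strictly from at least $1$ to $0$, so $\lambda$ is well defined and continuous. Put $Q=\rho P/(P+\lambda)$. Adding $\omega\otimes Q$ raises $\Theta$ by $\rho/(2(r-i))$.
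\end{proof}

If $\kappa_1$ is scalar on $E_0$, the condition on slopes holds at every solution.

Let $C$ be an open subset of the set of solutions outside $\cZ_j$. There is a connecting map $\delta:H^*_c(C)\to H^{*+1}_c(\cZ_j\cap\cY)$. We put
$$\partial(C;\beta,\varphi)=I_j(\delta\beta,\varphi),$$
and we omit $\beta$ when $C$ is compact and $\beta=1$.

Now suppose that we are given equations on $S_i$, scalar on $E_0$, together with a tame extension. Let $C$ be an open set of their solutions in $S_i$. We define $\partial(C;\beta,\varphi)$ by making the extension good along $C$. By convexity, the result does not depend on the good extension. It satisfies (a), (b) and homotopy invariance, since lemma \ref{good} applies with variables.

\subsection*{The cobordism}

Let $\psi=\Psi$ and $r\ge2$. Fix $\Lambda$ large enough for lemma \ref{apriori}, and fix a gap $\gamma$. Consider $(E_j)$ with a variable $\tau\in[0,\tau_0]$ and
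\begin{equation}\label{master}
G=\tau q(\Psi)+\epsilon\,\varpi\otimes\nu(\Psi)+\omega\otimes Q .
\end{equation}
Here $Q$ is the sum over $i$ of the terms given by lemma \ref{good}, applied to the set of all points of $S_i$ which satisfy the condition on slopes. Choose first $\epsilon$ and then $Q$ so small that $\epsilon\int\la\varpi,\omega'\ra<\gamma$ and
\begin{equation}\label{small}
0<\int\la\omega',\tr(\epsilon\,\varpi\otimes\nu+\omega\otimes Q)\ra<\gamma
\end{equation}
on the compact set $\cB_\Lambda\cap\{\|\Psi\|_2=1\}$.

By goodness, the sets $C_i$ of solutions in $S_i$, for $1\le i<r$, are compact. By \eqref{test} and \eqref{small} they miss $\tau=0$, and at $\tau=0$ we can scale $Q$ to zero without meeting reducibles. There are no solutions at $\tau_0$. So, on the compact space of all solutions, $\delta$ of the unit class of $\bigcup C_i$ is up to sign the Thom class of a level of $\tau$ near $0$. Therefore
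\begin{equation}\label{sum}
J_j(\varphi)=\pm\sum_{i=1}^{r-1}\partial(C_i;\varphi).
\end{equation}
There are two cases, according to whether the spinor generates a bundle of rank at least two or a line bundle.

\section{The first case}\label{first}

\begin{prop}\label{vanish}
For $2\le i<r$ we have $\partial(C_i;\varphi)=0$.
\end{prop}

\begin{proof}
We deform the equations on $S_i$ until they have no solutions. First add $a\,\omega\otimes\pi_{E(\Psi)}$ to \eqref{master}, with $a$ going from $0$ to a small $a_0\in(0,\gamma)$. Then keep $a=a_0$ and turn on the term of lemma \ref{apriori}, with $\theta$ going from $0$ to $1$.

There are no solutions at $\tau=\tau_0$. At $\tau=0$ there are none by \eqref{test} and \eqref{small}, because $(\omega,\omega')=0$. To see that the solutions in $S_i$ form a compact set, we must exclude a limit in some $S_{i_0}$ with $i_0<i$.

If $a\to0$, the limit solves \eqref{master}. Goodness there persists after adding $a\,\omega\otimes\pi_{E(\Psi)}$, which gives a contradiction. If $a$ has a positive limit, then the limit of the bundles $E(\Psi)$ has a non-zero parallel summand containing no part of the spinor. On this summand $f_A$ is $\eta+a\omega$ plus a constant multiple of $\omega'$. On the limit of the bundles $E_0$ it is $\eta$. So their values of $\slope\cdot\,\omega$ differ by $a\in(0,\gamma)$, which is impossible.

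At $\theta=1$ the two terms containing $\tau$ cancel in $\int\la\omega',\tr G\ra$. So \eqref{test} and \eqref{small} exclude solutions for every $\tau$.
\end{proof}

\section{The second case}\label{second}

The set $C_1$ is a finite union of compact pieces $C_L$, according to the line bundle $L=E(\Psi)$. Fix any $L$. Put $L_{j+1}=L$, $t=t_{j+1}$ and $n_i=n(\s\otimes L_i)$. Let $\overline{\cM}$ be the compact space of ideal solutions of $f_A=\eta$ on $E_0$. We may suppose that it is non-empty, since otherwise all the terms below vanish.

If $n_{j+1}\geq0$, then $D_B$ is surjective for an open dense set of connections $B$ on $L$. Indeed, suppose that its kernel and cokernel contain non-zero $\phi$ and $\phi'$. Unique continuation gives an imaginary $1$-form $\alpha$ with $(\alpha\cdot\phi,\phi')\ne0$, and moving $B$ along $\alpha$ shrinks the cokernel. We choose such a $B=B_{j+1}$, inequivalent to $B_1,\dots,B_j$ and with non-harmonic curvature.

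Consider $(E_{j+1})$ with $G=0$ and $s=s_{j+1}$. The words ``split'' and $\cZ_j$ still refer to the first $j$ lines. The solutions with $E(\Psi)=E(s)=L$ form the compact set
$$C'=\mathbb P(\ker D_B)\times\overline{\cM}\subset S_1 ,$$
on which $t$ is the hyperplane class.

\begin{prop}\label{sw}
If $\s\otimes L$ is not basic, then $\partial(C_L;\varphi)=0$. Otherwise
$$\partial(C_L;\varphi)=\pm SW(\s\otimes L)\,\partial(C';t^{\chi_h-1}\varphi).$$
\end{prop}

\begin{proof}
On $S_1$ we have $Q=0$, and on solutions $\eta$ is the self-dual harmonic part $\eta_0$ of $\slope E_0$. Deform $\tr\nu$ linearly to $1$. No solutions appear at $\tau=0$ or $\tau_0$, by \eqref{test} and lemma \ref{apriori}. The curvature equation on $L$ becomes
$$f_L=\Xi(\tau,\Psi),\qquad\Xi=\eta_0+\tau q(\Psi)+\epsilon\varpi .$$
With the Dirac equation, these are the perturbed Seiberg--Witten equations for $\sqrt\tau\,\Psi$. All their solutions have $0<\tau<\tau_0$.

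Abelian configurations do not bubble, so the values of $\Xi$ on $\cB_\Lambda$ form a relatively compact subset of $C^0$. Compose $\Xi$ with a Schauder projection. This replaces it by a uniformly close bounded map $\widehat\Xi$ with values in
$$\{f_\alpha+\eta':\alpha\in\mathcal A,\ \eta'\in H^+\},$$
where $\mathcal A$ is an affine space of smooth connections in Coulomb gauge, of finite even dimension. We include $B$ in $\mathcal A$ when it has been chosen. By general position, $\mathcal A$ contains no connection equivalent to $B_1,\dots,B_j$ and none with harmonic curvature.

Introduce $(\alpha,\eta')$ as variables, with $\alpha$ in a large open ball $\mathcal D\subset\mathcal A$. Write the equation as
$$f_L=f_\alpha+\eta',\qquad f_\alpha+\eta'-\widehat\Xi=0 .$$
At a solution, $L$ carries the connection $\alpha$ and no other summand of $E$ does. So the Laplacian on $\operatorname{Hom}((L,\alpha),E)$ has a simple lowest eigenvalue. We add its eigenvector $s$ by (a), and use $\pi_{j+1}$ to extend the projection onto $L$.

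Choose a finite dimensional space $W\subset\Gamma(S^-\otimes L)$ spanning the cokernel of $D_\alpha$ for all $\alpha\in\mathcal D$. Add a variable $w\in W$ of weight $t$, and write the Dirac equation as $D_A\Psi=sw$, $w=0$.

Now drop the finite dimensional equations $g=(w,\ f_\alpha+\eta'-\widehat\Xi)=0$. The solutions in $S_1$ with $E(\Psi)=E(s)$ become $\mathbb P\times\overline{\cM}$, where
$$\mathbb P=\{(\alpha,\tau,[\phi]):D_\alpha\phi\in W\}\cong\mathcal D\times(0,\tau_0)\times\C P^{n_{j+1}+\dim W-1}.$$
On this set $g$ is pulled back from $\mathbb P$, where its zero set is compact. So it has an Euler class $\beta\in H^*_c(\mathbb P)$, of degree $2\dim W+\dim\mathcal A+b^+$. By (b),
$$\partial(C_L;\varphi)=\pm\partial(\mathbb P\times\overline{\cM};\beta,\varphi).$$

For degree reasons $\beta=0$ unless $b^+$ is odd and $n_{j+1}\ge\chi_h$. In that case $\beta$ is a multiple of $t^{\dim W+\chi_h-1}$ times the class of a point of $\mathcal D\times(0,\tau_0)$. The multiple is $\int_{\mathbb P}\beta\,t^{n_{j+1}-\chi_h}$. This is the evaluation of $t^{n_{j+1}-\chi_h}$ on the perturbed Seiberg--Witten moduli space, that is, $\pm SW(\s\otimes L)$.

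Finally use (b) in the other direction. The class of a point and the factor $t^{\dim W}$ are replaced by the equations $\alpha=B$, $\tau=\tau_0/2$ and $w=0$. What remains is $(E_{j+1})$ with $G=0$, and the factor $t^{\chi_h-1}$.
\end{proof}

The next step moves the spinor from $L$ to $E_0$. Suppose that $\s\otimes L_i$ is basic and $D_{B_i}$ is surjective for all $i\le j+1$. Given $\varphi\in\cR_j$, use the variables $y-t$, $t_i-t$ $(i\le j)$ and $t$, and expand in powers of $t$:
$$t^{\chi_h-1}\varphi\prod_{i\le j}t_i^{-n_i}\equiv\sum_{0\le a<n_{j+1}}t^a\varphi_a\pmod{t^{n_{j+1}}}.$$
The $\varphi_a$ are rational functions of the differences only. Put
\begin{equation}\label{sharp}
\varphi^\sharp=\prod_{i\le j}t_i^{n_i}\sum_{0\le a<n_{j+1}}t^a\varphi_a .
\end{equation}
This lies in the ring $\cR_j$ for $m=j+1$, where it is congruent to $t^{\chi_h-1}\varphi$ modulo $t^{n_{j+1}}$.

\begin{prop}\label{move}
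If $n>n_1+\dots+n_{j+1}$, then $\partial(C';t^{\chi_h-1}\varphi)=\pm J_{j+1}(\varphi^\sharp)$.
\end{prop}

\begin{proof}
Since $t^{n_{j+1}}=0$ in $H^*(C')$, the left side equals $\partial(C';\varphi^\sharp)$.

{\em A second cobordism.} Omit $\Psi$ from $(E_{j+1})$, with $G=0$. The solutions with $E(s)=L$ form a copy of $\overline{\cM}$. Lemma \ref{good}, with $\psi=s$, gives a term $\omega\otimes Q_s$ which makes these equations good along $\overline{\cM}$. Call the result the {\em base problem}. Choose an invariant continuous function $h\ge0$ of its configurations, vanishing on $\overline{\cM}$. We arrange that, among split configurations, $\{h\le2\}$ is a small compact neighbourhood of $\overline{\cM}$ on which $\Theta>0$.

Over $\{h\le2\}$ consider $(E_{j+1})$ with
$$G=\omega\otimes Q_s+\epsilon'\varpi\otimes\nu\big((1-\pi_{j+1})\Psi\big).$$
The second term does not affect $\Theta$. So for $\epsilon'\ge0$ every solution has $E(s)=E'$ or $E(s)=L$. Those of the first kind lie in $\cZ_j$. For small $\epsilon'$, those of the second kind lie in $\{h<1\}$, by compactness.

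Let $\epsilon'>0$ be small. At a solution of the second kind write $E'=L\oplus E_0$ and $\Psi=\Psi_L+\Psi_0$. If $\Psi_0\ne0$, then $\Psi_0$ generates $E_0$, by \eqref{test} applied to $E_0$. If also $\Psi_L\ne0$, the solution lies in $\cZ_j$. So the solutions outside $\cZ_j$ form two compact sets. One is $C'$, where $\Psi_0=0$. The other is the set $C''$ where $\Psi_L=0$. The latter is the space of pairs for $j+1$ lines, so $\partial(C'';\varphi^\sharp)=J_{j+1}(\varphi^\sharp)$. With $\beta=h^*e_{3/2}$ we obtain
\begin{equation}\label{two}
\partial(C';\varphi^\sharp)+J_{j+1}(\varphi^\sharp)=\pm I_j(\beta,\varphi^\sharp).
\end{equation}

{\em The term of $C'$.} We must check that $\partial(C';\varphi^\sharp)$ in \eqref{two} agrees with the one defined by an extension which is good for $\psi=\Psi$. Let $Q_\Psi$ be a small term given by lemma \ref{good} along $C'$. It is enough to show that, for $\theta\in[0,1]$, the perturbation $G+\theta\omega\otimes Q_\Psi$ has no solutions near $C'$ with $1<\rk E(\Psi)<r$.

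At such a solution $s$ lies in $E(\Psi)$, since its eigenvalue is simple and $s^*\Psi\ne0$. Let $E''$ be the complement of $E(\Psi)$ in $E'$. If $\rk E(s)>1$, then $\Theta(x,E'')>0$ for $\psi=s$, a contradiction. If $E(s)=L$, compare the slopes of $E(\Psi)\ominus L$ and $E''$. Pair them with $\omega$ if $\theta Q_\Psi\ne0$, and with $\omega'$ otherwise. In both cases the difference is positive and smaller than a gap, again a contradiction.

{\em The right side of \eqref{two} vanishes.} On $\{1<h<2\}$ all solutions lie in $\cZ_j$, so we may let $\epsilon'$ go to $0$. Then $\Psi$ occurs only in its own equations. Consider one term $t^a\varphi_a\prod t_i^{n_i}$ of $\varphi^\sharp$.

By (b), we may replace $\prod t_i^{n_i}$ by the equations $s_i^*\Psi\perp\ker D_{B_i}$, $i\le j$. The variables which represent the denominator of $\varphi_a$ have weights $t_i-t_{i'}$, and we include them in the base problem. The diagonal circle acts trivially on the base problem, so we use the torus $T_j$ there. Forgetting $\Psi$ gives a proper map from all solutions, split or not, to solutions of the base problem. Both $\beta$ and the numerator of $\varphi_a$ are pulled back by this map.

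Take a base solution with stabiliser $T_i$, near the support of $\beta$. It splits off $L_1,\dots,L_i$, with connections close to $B_1,\dots,B_i$. The Dirac equation and the new equations force the components of $\Psi$ in these lines to vanish. So every solution above it has stabiliser $T_i$. Therefore $\delta_1\cdots\delta_j$ commutes with pull-back. We are left with $\la t^a\beta'\ra$, where $\beta'$ is pulled back from a compactly supported class on the free part of the base.

Make the base problem regular, of dimension $d$, and then perturb only the equations for $\Psi$. The total dimension is $d+2(n-1-\sum_{i\le j}n_i)$. Since $a<n_{j+1}$, the relevant component of $\beta'z$ has degree at least
$$d+2(n-n_1-\dots-n_{j+1})>d .$$
It vanishes on the base, by \eqref{top}.
\end{proof}

\section{Proof of main Theorem}

We begin by showing that
\begin{equation}\label{start}
J_0(y^{n-1})=\pm D^N_{X,c}(z).
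\end{equation}
Since $c$ is coprime to $N$, for a generic metric there are no reducible ideal solutions of $f_A=\eta$. By compactness there are none for small $G$. So we may deform $G$ to a small regular holonomy perturbation, which is smooth and tame by \cite[\S3.2]{Kr}. The trace of the equation fixes $\eta$ and the determinant connection. The curvature equation then defines Kronheimer's moduli space.

Now perturb only the Dirac equation. By \eqref{top}, $z$ is the pull-back of a combination of point classes of the top stratum, of total weight $D^N_{X,c}(z)$. The fibre over a generic point is the zero set of a perturbed linear operator of index $n$ on a projective space. There $y$ is the hyperplane class, so $y^{n-1}$ integrates to $1$. This proves \eqref{start}.

Equation \eqref{sum} and propositions \ref{vanish}, \ref{sw} and \ref{move} give, for $j\le N-2$,
$$J_j(\varphi)=\pm\sum_{L_{j+1}}SW(\s\otimes L_{j+1})\,J_{j+1}(\varphi^\sharp).$$
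Only basic classes occur, so the hypothesis of proposition \ref{move} follows from \eqref{big}.

It remains to compute $J_{N-1}$. Here $E'$ is the line bundle $L_N=c-\sum_{i<N}L_i$, and the cycle $\bx$ has degree
$$\ell=k-\sum_{i<i'}L_i\cdot L_{i'} .$$
If $\ell<0$ there are no solutions. Otherwise deform $G$ on $E'$ to $f_{B_N}$, where $B_N$ is inequivalent to the other $B_i$. No reducibles appear, because $E'$ has rank one. Add the lowest eigenvector $s_N$, and use $\pi_N$ for the projection onto $E'$.

If we drop the equation $\|\Psi\|_2=1$, the result is a non-degenerate local problem. Indeed, the variables in $H^+$ and the $\lambda_i$ span the cokernel on fixed configurations, and the equations $\|s_i\|_2=1$ remove the kernel. Its split solutions form $(\ker D_{B_N}/U(1))\times\operatorname{Sym}^\ell X$. On this set $\delta_N1$ is, up to sign, the Thom class of $\|\Psi\|_2=1$. By (b) and lemma \ref{residue},
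$$J_{N-1}(\varphi)=\pm\varepsilon(L)\Res(\varphi Z_\ell(z)).$$
The sign $\varepsilon(L)$ compares the orientations given by $\bigoplus L_i$ and by $c\oplus0\oplus\dots\oplus0$. It is determined by intersection numbers.

Let $\varphi_L$ be obtained from $y^{n-1}$ by applying \eqref{sharp} $N-1$ times. It depends only on $n$, $\chi_h$ and $n_1,\dots,n_{N-1}$. We have proved that
\begin{equation}\label{formula}
D^N_{X,c}(z)=\pm\sum_{L_1,\dots,L_{N-1}}\varepsilon(L)\prod_{i<N}SW(\s\otimes L_i)\,\Res\big(\varphi_LZ_\ell(z)\big),
\end{equation}
with $y=\frac1N\sum t_i$ and $Z_\ell=0$ for $\ell<0$. When $X$ has Seiberg--Witten simple type, \eqref{sharp} gives
$$\varphi_L=\frac{(y-t_1)^{n-1}(t_1\cdots t_{N-1})^{\chi_h}}{(t_1-t_2)\cdots(t_{N-2}-t_{N-1})\,t_{N-1}} .$$

Put $\ft_i=\s\otimes L_i$. By theorem \ref{local}, each coefficient in \eqref{formula} is a universal function of the numbers listed in theorem \ref{main}. This proves the theorem. \qed

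\medskip

For coprime $c$, corollary \ref{nonew} follows at once, since an isometry carries a characteristic class satisfying \eqref{big} to another one. For other $c$ we pass to the blow-ups. By the blow-up formula \cite{FS1}, the hypotheses of the corollary are preserved.

\end{document}
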